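\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\ext}{\operatorname{ext}}
\newcommand{\nb}{\operatorname{nb}}
\newcommand{\capb}{\operatorname{cap}}

\title{Distributed Conflict Coloring Needs Nearly $\sqrt{\Delta}$ Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Conflict coloring generalizes vertex coloring by letting each edge specify which pairs of colors its endpoints may not take. Fraigniaud, Heinrich, and Kosowski [FOCS~'16] showed that if the lists are long enough for greedy coloring, the problem can be solved in $\tilde O(\sqrt\Delta)+\log^*n$ rounds of the LOCAL model. The $\log^*n$ term is known to be necessary. Whether the $\sqrt\Delta$ term is necessary has remained open.

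We prove that it is, up to polylogarithmic factors. Every algorithm with runtime $f(\Delta)+O(\log^*n)$, deterministic or randomized, has $f(\Delta)=\Omega(\sqrt{\Delta/\log\Delta})$. This holds on trees, with $\Delta+1$ colors, and when the forbidden pairs of each edge form a matching. For $q$ colors, $\Delta<q\le\Delta^2$, the optimal dependence on the degree is $\tilde\Theta(\Delta/\sqrt q)$. The proof extracts from an arbitrary algorithm a structure resembling the mechanism of the sublinear-in-$\Delta$ algorithm of Fu, Yin, and Zheng, in which each vertex commits at its own time to a short list that few neighbors contest. As an application of the method, we show that ordinary $(\Delta+1)$-coloring needs more than $\Delta/4$ rounds in the SET-LOCAL model. This improves the $\Omega(\Delta^{1/3})$ bound of Hefetz, Kuhn, Maus, and Steger [DISC~'16], and is tight up to a constant factor.
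\end{abstract}

\section{Introduction}\label{sec:intro}

A recurring question in distributed computing is how long a network needs to do what a sequential greedy algorithm does in one sweep. For maximal matching and maximal independent set the answer is known: if the dependence on the network size $n$ is held at $O(\log^*n)$, the best dependence on the maximum degree $\Delta$ is linear~\cite{BEK14,BBHORS21}. For greedy coloring problems, the dependence on $\Delta$ has been studied since Linial's work~\cite{Linial92} and is much less understood.

We work in the LOCAL model. The network is an $n$-vertex graph of maximum degree at most $\Delta$, with distinct identifiers from $[n]=\{0,\dots,n-1\}$. Initially a vertex knows $n$, $\Delta$, the identifiers of itself and its neighbors, and the input on itself and its incident edges. In each round it exchanges messages of unlimited size with its neighbors. A randomized algorithm may fail with probability at most $1/n$.

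The problem we study was introduced in the distributed setting by Fraigniaud, Heinrich, and Kosowski~\cite{FHK16}. Its basic special case is known in graph theory as correspondence coloring, or DP-coloring~\cite{DP18}.

\begin{definition}[\textbf{Conflict Coloring}]\label{def:conflict}
In \emph{$(\ell,\delta)$-conflict coloring}, every vertex has a list of $\ell$ colors. Every edge carries a bipartite graph of forbidden pairs, of maximum degree at most $\delta$, between the lists of its endpoints. Each vertex must pick a color from its list so that no edge receives a forbidden pair.

\emph{Correspondence $q$-coloring} is the following special case with $\ell=q$ and $\delta=1$.
\begin{itemize}
\item An \emph{instance} $\pi$ gives each edge $xy$ a bijection $\pi_{xy}:[q]\to[q]$, where $\pi_{yx}=\pi_{xy}^{-1}$.
\item A coloring $\phi$ with values in $[q]$ is \emph{valid} if $\phi(y)\neq\pi_{xy}(\phi(x))$ for every edge $xy$.
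\end{itemize}
\end{definition}

When all bijections are the identity, this is ordinary $q$-coloring. Greedy coloring succeeds whenever $\ell/\delta>\Delta$, and the main theorem of \cite{FHK16} is that all such instances can be solved deterministically in $\tilde O(\sqrt\Delta)+\log^*n$ rounds.\footnote{The notations $\tilde O$ and $\tilde\Theta$ suppress factors polylogarithmic in $\Delta$. Logarithms without a base are binary.} This was also the first bound with exponent $1/2$ for ordinary $(\Delta+1)$-coloring. For that problem, the logarithmic factors were recently removed by Fuchs and Kuhn~\cite{FK26}, who list going below $\sqrt\Delta$ among the main open questions of the area.

Lower bounds have not kept pace. For palettes of more than $\Delta$ colors, we are aware of no published LOCAL lower bound that grows polynomially with $\Delta$, even for conflict coloring. Such a bound is known in the weaker SET-LOCAL model, where the complexity of $(\Delta+1)$-coloring lies between $\Omega(\Delta^{1/3})$~\cite{HKMS16} and $O(\Delta)$~\cite{BEG21}, apart from a $\log^*$ term.

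This leaves two questions. Can conflict coloring with $\ell/\delta>\Delta$ be solved in $O(\Delta^{1/2-\varepsilon}+\log^*n)$ rounds for some $\varepsilon>0$? And what is the right exponent in SET-LOCAL?

\subsection{Our results}

We settle both questions. The answer to the first is no.

\begin{theorem}[\textbf{Lower Bound for Conflict Coloring}]\label{thm:main}
There are constants $\gamma>0$ and $\Delta_0$ such that the following holds for all $\Delta\ge\Delta_0$, $q\ge\Delta+1$, and $n>\Delta$. Every deterministic LOCAL algorithm for correspondence $q$-coloring on $n$-vertex trees of maximum degree at most $\Delta$ needs at least
\[
\gamma\cdot\min\left\{\frac{\Delta}{\sqrt{q\log q}},\ \log_\Delta n\right\}-2
\]
rounds. For randomized algorithms, the same holds with $\log_\Delta\log n$ in place of $\log_\Delta n$.
\end{theorem}

Take $q=\Delta+1$ and $n=2^{\Delta^\Delta}$, so that $\log^*n=O(\log^*\Delta)$. Then any runtime of the form $f(\Delta)+O(\log^*n)$ must have $f(\Delta)=\Omega(\sqrt{\Delta/\log\Delta})$. Hence the algorithm of \cite{FHK16} is optimal up to polylogarithmic factors in $\Delta$. In terms of $n$ alone, choosing $\Delta=\lceil\log^3n\rceil$ or $\Delta=\lceil(\log\log n)^3\rceil$ gives $\Omega(\log n/\log\log n)$ deterministic rounds and $\Omega(\log\log n/\log\log\log n)$ randomized rounds.

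The dependence on $q$ is nearly optimal too. The range $\Delta<q<2\Delta$ is covered by \cite{FHK16}, and the next theorem covers the rest.

\begin{theorem}[\textbf{Matching Algorithm for Larger Palettes}]\label{thm:upper}
For $2\Delta\le q\le\Delta^2$, correspondence $q$-coloring can be solved deterministically in $O(\Delta\log^{3/2}\Delta/\sqrt q+\log^*n)$ rounds.
\end{theorem}

Our lower-bound proof has a parallel in the algorithm of Fu, Yin, and Zheng~\cite{FYZ22}, which builds on \cite{Barenboim16,BEG21}. It gives each vertex a time slot and a short list of colors. Collisions between the lists of neighbors in the same slot are tolerated, provided each vertex is responsible for few of them. We prove that \emph{every} correct algorithm yields such a system of timed lists with few collisions. We then exhibit an instance on which no such system fits into a short time.

\paragraph{An application to ordinary coloring.}
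The algorithm of \cite{FYZ22} counts colliding neighbors, which SET-LOCAL does not allow. The following model measures how much counting an algorithm uses.

\begin{definition}[\textbf{The $b$-Counting Model}]\label{def:counting}
Let $b\ge1$ be an integer. Vertices have no identifiers. Each knows only $\Delta$, $m$, and its own color in a proper input $m$-coloring. In every round each vertex broadcasts a message. For every possible message, it then learns the minimum of $b$ and the number of neighbors that sent it. Algorithms are deterministic and must work for every proper input coloring.
\end{definition}

The case $b=1$ is color reduction in the SET-LOCAL model of \cite{HKMS16}.

\begin{theorem}[\textbf{Tight Bounds under Limited Counting}]\label{thm:counting}
Let $\Delta\ge1$ and consider the $b$-counting model.
\begin{enumerate}[label=(\alph*)]
\item Let $k\ge1$ satisfy $b(k-1)\le\Delta$ and $m\ge q+k$. If a $T$-round algorithm properly $q$-colors all trees of maximum degree at most $\Delta$, then
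\[
T\cdot q\ \ge\ k\,\bigl(\Delta+1-b(k-1)\bigr).
\]
In particular, $T>\Delta^2/(4bq)$ whenever $m\ge q+\Delta$.
\item On all graphs, $O(\Delta/b+\log^*m)$ rounds suffice for $(\Delta+1)$-coloring if $b\le\Delta^{1/4}$, and for $O(\Delta)$-coloring if $b\le\sqrt\Delta$.
\end{enumerate}
\end{theorem}

For SET-LOCAL with $q=\Delta+1$ and $m\ge2\Delta+1$, the choice $k=\lfloor\Delta/2\rfloor+1$ gives $T\ge(\Delta+3)/4$. So the linear dependence on $\Delta$ achieved in \cite{BEG21} is optimal in that model. For $O(\Delta^{1+\eta})$ colors, the bound of \cite{HKMS16} improves from $\Omega(\Delta^{(1-\eta)/3})$ to $\Omega(\Delta^{1-\eta})$.

The algorithm of \cite{FYZ22} uses identifiers only as an input coloring, and multiplicities only in comparisons with $\Delta^{1/4}$. It therefore runs with $b=\lfloor\Delta^{1/4}\rfloor+1$. By part (a), its exponent $3/4$ is optimal for this amount of counting.

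\paragraph{Scope.}
Theorem~\ref{thm:main} uses the freedom to choose the bijections, and Theorem~\ref{thm:counting} uses the limit on counting. Neither gives a lower bound for ordinary $(\Delta+1)$-coloring in the unrestricted LOCAL model.

\subsection{Related Work}

Linial~\cite{Linial92} computed an $O(\Delta^2)$-coloring in $O(\log^*n)$ rounds and showed that $\Omega(\log^*n)$ rounds are needed. For $\Delta+1$ colors, the dependence on the degree went down to $O(\Delta\log\Delta)$~\cite{SV93,KW06}, $O(\Delta)$~\cite{BEK14}, $O(\Delta^{3/4}\log\Delta)$~\cite{Barenboim16}, $\tilde O(\sqrt\Delta)$~\cite{FHK16,BEG21,MT20}, and $O(\sqrt\Delta)$~\cite{FK26}. A central tool in the sublinear bounds is the arbdefective coloring of Barenboim and Elkin~\cite{BE11}. Maus~\cite{Maus21} gave a simple trade-off between colors and rounds. Our two upper bounds are adaptations of \cite{FYZ22,Maus21,MT20}. The main contribution of this paper is the lower bounds.

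Round elimination~\cite{BFHKLRSU16,Brandt19} has produced lower bounds for $\Delta$-coloring~\cite{BFHKLRSU16,CKP19}, and for maximal matching, maximal independent set, and ruling sets~\cite{BBHORS21,BBKO22}. It also applies when the network is known in advance~\cite{BBBO24}. These problems are not conflict coloring problems with $\ell/\delta>\Delta$. One-round color reduction is well understood~\cite{SV93,KW06,HKMS16,Maus21}. For $T=b=1$, the inequality in Theorem~\ref{thm:counting}(a) is the one-round bound of Maus~\cite{Maus21}.

Several ingredients of our proofs have appeared elsewhere. The alternating unions and intersections of Section~\ref{subsec:contest} are a form of round elimination and of the games of Marks~\cite{Marks16}, which were brought to the LOCAL model in \cite{BCGGRV22}. Repeatedly absorbing small non-expanding sets is familiar from proof complexity~\cite{AR01}. Random bijections were used by Bernshteyn~\cite{Bernshteyn16} to bound correspondence chromatic numbers from below. Following a clique of views from round to round is the approach of \cite{HKMS16}. The passage to randomized algorithms follows \cite{CKP19}.

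\section{Preliminaries}\label{sec:prelim}

\paragraph{Ramanujan graphs.}
We need regular graphs with large girth and no very negative eigenvalue.

\begin{theorem}[Lubotzky, Phillips, Sarnak~\cite{LPS88}]\label{thm:lps}
Let $p<p'$ be primes congruent to $1$ modulo $4$, with $p$ a quadratic residue modulo $p'$. There is a $(p+1)$-regular graph on $p'(p'^2-1)/2$ vertices, of girth at least $2\log_pp'$, whose adjacency eigenvalues are all at least $-2\sqrt p$.
\end{theorem}

\begin{lemma}\label{lem:graphs}
There is a constant $\kappa\ge1$ such that, for all sufficiently large $\Delta$ and all integers $j\ge1$, there is a $d$-regular graph with $\Delta/2\le d\le\Delta$, at most $\Delta^{\kappa j}$ vertices, girth at least $2j$, and all eigenvalues at least $-2\sqrt d$.
\end{lemma}

\begin{proof}
For large $\Delta$, the prime number theorem for arithmetic progressions gives a prime $p\equiv1\pmod4$ with $\Delta/2\le p<\Delta$. Linnik's theorem~\cite{Linnik44} states that, for an absolute constant $L$ and every $M\ge2$, some prime $p'\equiv1\pmod M$ is at most $M^L$. Apply it with $M=4p^j$, so that $p^j<p'\le p^{2Lj}$. Since $p'\equiv1\pmod{4p}$, quadratic reciprocity shows that $p$ is a residue modulo $p'$. Theorem~\ref{thm:lps} now gives the lemma with $\kappa=6L$.
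\end{proof}

\paragraph{Random permutations.}
We bound the probability that a permutation avoids a set of pairs by means of a permanent.

\begin{theorem}[Br\`egman~\cite{Bregman73}]\label{thm:bregman}
A $q\times q$ zero-one matrix with positive row sums $r_1,\dots,r_q$ has permanent at most $\prod_i(r_i!)^{1/r_i}$.
\end{theorem}

\begin{lemma}\label{lem:avoid}
Let $F\subseteq[q]\times[q]$, and let $\sigma$ be a uniformly random permutation of $[q]$. The probability that no pair $(\alpha,\sigma(\alpha))$ lies in $F$ is at most $2^{-|F|/q}$.
\end{lemma}

\begin{proof}
Put $\psi(r)=(r!)^{1/r}$. For $2\le r\le q$, the AM--GM inequality gives $\psi(r-1)\le r/2$. Hence $(\psi(r)/\psi(r-1))^r=r/\psi(r-1)\ge2$, and so $\psi(r-1)\le2^{-1/q}\psi(r)$.

Let $f_\alpha$ be the number of pairs of $F$ in row $\alpha$. If some $f_\alpha$ equals $q$, the probability is zero. Otherwise, by Theorem~\ref{thm:bregman}, the number of permutations avoiding $F$ is at most
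\[
\prod_\alpha\psi(q-f_\alpha)\le2^{-|F|/q}\,\psi(q)^q=2^{-|F|/q}\,q!.\qedhere
\]
\end{proof}

\section{The Lower Bound for Conflict Coloring}\label{sec:local}

\paragraph{A first attempt and why it fails.}
With at most $\Delta$ colors, an adversary can assign one neighbor of a vertex $x$ to each color. It builds the input behind that neighbor so that $x$ cannot safely output the color. With $\Delta+1$ colors there are not enough neighbors for this. The adversary must decide which colors deserve a neighbor, and the algorithm can react by moving to the others.

\paragraph{Our approach.}
We let the adversary decide as late as possible. By default, a neighbor of $x$ just continues with its own view. Only when a small set of colors is about to be contested by too few neighbors does the adversary assign neighbors to those colors. Such a set is a short list with few competitors, which is the object that the algorithm of \cite{FYZ22} constructs deliberately. A vertex that outlasts the adversary must have accumulated many colors in such lists.

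Throughout this section, $R\ge1$ is an integer and $H$ is a fixed $d$-regular graph with $d\ge3$, $N$ vertices, and girth at least $2R+2$. Let $B_t(x)$ be the set of edges lying on paths of length at most $t$ that start at $x$. Thus $B_0(x)=\emptyset$.

A \emph{radius-$R$ rule} is a family of functions $A_x$, one for each vertex of $H$. The function $A_x$ maps the restriction of an instance to $B_R(x)$ to a color in $[q]$. We require the resulting coloring to be valid for every instance. A rule may depend on $H$ in any way, so the lower bound will hold even if the whole network is known in advance.

\begin{definition}[\textbf{Schedules}]\label{def:schedule}
An \emph{$(R,s)$-schedule} consists of a set $U$ of at least $N/3$ vertices and, for each $x\in U$, pairwise disjoint lists $D_0(x),\dots,D_{R-1}(x)\subseteq[q]$ of total size $s$. An edge $xy$ \emph{collides} under an instance $\pi$ if $x,y\in U$ and $\pi_{xy}(D_t(x))\cap D_t(y)\ne\emptyset$ for some $t$.
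\end{definition}

The proof rests on two lemmas.

\begin{lemma}[\textbf{From Algorithms to Schedules}]\label{lem:extract}
Suppose that a radius-$R$ rule exists, and let $1\le s\le d/4$ be an integer. Then every instance has an $(R,s)$-schedule with at most $4sN$ colliding edges.
\end{lemma}

\begin{lemma}[\textbf{A Hard Instance}]\label{lem:hard}
Suppose that all eigenvalues of $H$ are at least $-2\sqrt d$. Let $q\ge d$, $s=\lceil\sqrt{q\log q}\,\rceil$, and $R\le d/(216s)$. Then there is an instance under which every $(R,s)$-schedule has more than $4sN$ colliding edges.
\end{lemma}

Sections~\ref{subsec:contest} and~\ref{subsec:extract} prove the first lemma, and Section~\ref{subsec:hard} proves the second. Section~\ref{subsec:main} derives Theorem~\ref{thm:main}.

\subsection{Contested colors}\label{subsec:contest}

Fix a radius-$R$ rule. For an edge $xy$, put $B_t(xy)=\{xy\}\cup B_t(x)\cup B_t(y)$. By the girth assumption, the edges of $B_R(xy)$ form a tree. Therefore, for $0\le t<R$:
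\begin{enumerate}[label=(B\arabic*),leftmargin=*]
\item $B_{t+1}(x)\cap B_{t+1}(y)=B_t(xy)$ and $B_{t+1}(x)\cup B_{t+1}(y)=B_{t+1}(xy)$.
\item $B_{t+1}(x)$ is the union of the sets $B_t(xy)$ over the neighbors $y$ of $x$. Any two of these sets intersect exactly in $B_t(x)$.
\end{enumerate}

A \emph{$t$-view of $x$} is an assignment of bijections to the edges of $B_t(x)$. A \emph{$t$-view of $xy$} is such an assignment on $B_t(xy)$. For each ordered pair of neighbors $x,y$, we define sets of colors $K_{xy}(\cdot)$ by downward induction. For an $R$-view $V$ of $x$, let $K_{xy}(V)=\{A_x(V)\}$. For $0\le t<R$, a $t$-view $E$ of $xy$, and a $t$-view $V$ of $x$, let
\begin{align*}
K_{xy}(E)&=\bigcup\,\{K_{xy}(V')\mid V'\text{ is a $(t+1)$-view of $x$ extending }E\},\\
K_{xy}(V)&=\bigcap\,\{K_{xy}(E')\mid E'\text{ is a $t$-view of $xy$ extending }V\}.
\end{align*}
When the vertex $x$ is understood, we say that $y$ \emph{contests} the color $\alpha$ in a view $Z$ if $\alpha\notin K_{xy}(Z)$. Three properties follow directly.
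\begin{enumerate}[label=(C\arabic*),leftmargin=*]
\item If $y$ contests $\alpha$ in a $t$-view $V$ of $x$ with $t<R$, then it does so in some $t$-view of $xy$ extending $V$.
\item If $y$ contests $\alpha$ in a $t$-view $E$ of $xy$, then it does so in every $(t+1)$-view of $x$ extending $E$.
\item In an $R$-view $V$ of $x$, no neighbor contests $A_x(V)$.
\end{enumerate}

The next claim is the only place where we use the correctness of the rule.

\begin{claim}\label{cl:disjoint}
Let $E$ be a $t$-view of $xy$ with $t<R$, and let $\pi_{xy}$ be the bijection that it assigns to $xy$. Then $\pi_{xy}(K_{xy}(E))\cap K_{yx}(E)=\emptyset$.
\end{claim}

\begin{proof}
We use downward induction on $t$. Suppose that $\alpha\in K_{xy}(E)$ and $\beta=\pi_{xy}(\alpha)\in K_{yx}(E)$. There are $(t+1)$-views $V$ of $x$ and $W$ of $y$, both extending $E$, with $\alpha\in K_{xy}(V)$ and $\beta\in K_{yx}(W)$. By (B1), their union $E'$ is a $(t+1)$-view of $xy$.

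If $t+1=R$, the rule gives $x$ and $y$ the forbidden pair $(\alpha,\beta)$ on any instance extending $E'$, which is impossible. If $t+1<R$, then $\alpha\in K_{xy}(V)\subseteq K_{xy}(E')$ and $\beta\in K_{yx}(W)\subseteq K_{yx}(E')$. This contradicts the induction hypothesis.
\end{proof}

Each vertex has a single $0$-view, the empty assignment $\emptyset$.

\begin{claim}\label{cl:start}
Let $s\le d/4$. Let $U$ be the set of vertices $x$ that have at least $s$ neighbors $y$ with $K_{xy}(\emptyset)=\emptyset$. Then $|U|\ge N/3$.
\end{claim}

\begin{proof}
Suppose that an edge $xy$ had $\alpha\in K_{xy}(\emptyset)$ and $\beta\in K_{yx}(\emptyset)$. Take a $0$-view $E$ of $xy$ whose bijection maps $\alpha$ to $\beta$. Then $\alpha\in K_{xy}(E)$ and $\beta\in K_{yx}(E)$, contradicting Claim~\ref{cl:disjoint}. So at least one of the two sets is empty on every edge. Counting edges gives $Nd/2\le|U|d+(N-|U|)d/4$, and hence $|U|\ge N/3$.
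\end{proof}

\subsection{Extracting a schedule}\label{subsec:extract}

Fix an instance $\pi$ and an integer $1\le s\le d/4$. For $t=0,\dots,R$ we construct a $t$-view $V_t(x)$ for every vertex $x$. The views of different vertices need not come from a common instance.

Each edge is either \emph{intact} or \emph{broken}, and each vertex is either \emph{active} or \emph{inactive}. An active vertex $x$ has a set $G(x)$ of fewer than $s$ \emph{guarded} colors. Each guarded color is assigned its own neighbor of $x$, called its \emph{guard}. At the start of step $t$, all edges from a vertex to its guards are broken, and the following invariants hold.
\begin{enumerate}[label=(I\arabic*),leftmargin=*]
\item Every intact edge $xy$ has a $t$-view $E_t(xy)$ that extends both $V_t(x)$ and $V_t(y)$, and that assigns $\pi_{xy}$ to $xy$.
\item If $x$ is active, each color in $G(x)$ is contested by its guard in $V_t(x)$.
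\item If $x$ is active and $S\subseteq[q]\setminus G(x)$ has size at most $s$, then at least $|S|$ neighbors of $x$, none of them a guard of $x$, contest some color of $S$ in $V_t(x)$.
\end{enumerate}

Initially all edges are intact, the active vertices are those in the set $U$ of Claim~\ref{cl:start}, and there are no guards. Invariant (I3) holds because each $x\in U$ has $s$ neighbors that contest every color. The other two invariants are immediate. Step $t$, for $0\le t<R$, has two parts.

\paragraph{Choosing the lists.}
An inactive vertex sets $D_t(x)=\emptyset$. Let $x$ be active. For a set $S$ of colors, let $\Gamma(S)$ be the set of neighbors $y$ such that $xy$ is intact and $y$ contests some color of $S$ in $E_t(xy)$. No current guard of $x$ belongs to $\Gamma(S)$. Vertex $x$ starts with $D=Y=\emptyset$ and repeats the following.
\begin{enumerate}
\item Look for a set $S\subseteq[q]\setminus(G(x)\cup D)$ with $|S|\le s$ and $|\Gamma(S)\setminus Y|<|S|$. If there is none, stop.
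\item Add $S$ to $D$. If now $|G(x)|+|D|\ge s$, become inactive and stop.
\item Enlarge $Y$ to a set of $|D|$ neighbors, none a current guard, that has a perfect matching with $D$ in which each neighbor contests its color in $V_t(x)$.
\end{enumerate}
The third operation is always possible. At that point $|D|<s$, so (I3) is Hall's condition for $D$. We can therefore extend the previous matching along augmenting paths, and this keeps every matched neighbor matched. The loop ends because each set $S$ is nonempty.

Vertex $x$ sets $D_t(x)=D$ and \emph{marks} its edges to $Y\cup\Gamma(D)$. If $x$ is still active, it adds $D$ to $G(x)$ and appoints the matched vertices of $Y$ as the guards of these colors.

\paragraph{Extending the views.}
For each neighbor $y$, every vertex $x$ picks a $t$-view of $xy$ extending $V_t(x)$.
\begin{itemize}
\item If $x$ is still active and $y$ is one of its guards, old or new, it picks a view in which $y$ contests the color that it guards. Such a view exists by (C1).
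\item Otherwise, if $xy$ is intact, it picks $E_t(xy)$.
\item In the remaining case it picks any view.
\end{itemize}
By (B2), the union of the views picked by $x$ is a $(t+1)$-view of $x$, which we take as $V_{t+1}(x)$. Finally, the edges from each vertex to its new guards are declared broken.

\begin{claim}\label{cl:invariants}
The invariants hold for $t+1$.
\end{claim}

\begin{proof}
If $xy$ is still intact, both endpoints picked $E_t(xy)$. By (B1), we can take $E_{t+1}(xy)$ to be the union of $V_{t+1}(x)$ and $V_{t+1}(y)$. This gives (I1). Invariant (I2) follows from the views picked for the guards and from (C2).

For (I3), let $x$ be still active, and let $S$ be a set of at most $s$ colors that are still unguarded. The loop stopped in its first operation, so $|\Gamma(S)\setminus Y|\ge|S|$. No vertex $y\in\Gamma(S)\setminus Y$ is a guard of $x$, and $x$ picked $E_t(xy)$ for each of them. By (C2), each of them contests a color of $S$ in $V_{t+1}(x)$.
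\end{proof}

\begin{claim}\label{cl:marks}
In step $t$, vertex $x$ marks at most $2|D_t(x)|$ edges.
\end{claim}

\begin{proof}
Let $S_1,S_2,\dots$ be the disjoint sets added to $D$. Since $Y$ only grows, its final value satisfies $|\Gamma(S_i)\setminus Y|<|S_i|$ for all $i$. As $\Gamma(D)=\bigcup_i\Gamma(S_i)$, we get $|\Gamma(D)\setminus Y|\le|D|$. Also $|Y|\le|D|$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:extract}]
No vertex $x$ is active after step $R-1$. Indeed, by (C3), no neighbor contests $\alpha=A_x(V_R(x))$ in $V_R(x)$. For an active vertex, this would contradict (I2) if $\alpha$ were guarded, and (I3) with $S=\{\alpha\}$ otherwise.

Thus every $x\in U$ becomes inactive in some step. Its lists are pairwise disjoint. Their total size is at least $s$, and it is less than $2s$ because the last set added has size at most $s$. By Claim~\ref{cl:marks}, at most $4sN$ edges are ever marked.

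Let $xy$ be an edge inside $U$ that neither endpoint ever marks. Only marked edges are broken, so $xy$ is always intact. Because it is not marked, in each step $t$ we have
\[
D_t(x)\subseteq K_{xy}(E_t(xy))\qquad\text{and}\qquad D_t(y)\subseteq K_{yx}(E_t(xy)).
\]
By (I1) and Claim~\ref{cl:disjoint}, the edge does not collide under $\pi$. To finish, delete colors until each vertex of $U$ has exactly $s$ in total. This creates no collision.
\end{proof}

\subsection{The hard instance}\label{subsec:hard}

If $R$ is small, many neighbors must use their lists at the same time. Random bijections then make it very unlikely that almost all of these lists miss each other.

\begin{proof}[Proof of Lemma~\ref{lem:hard}]
Choose the bijections of the edges independently and uniformly. Fix an $(R,s)$-schedule and a set $Z$ of at most $4sN$ edges. We bound the probability that no edge outside $Z$ collides.

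Let $f_t(x)=|D_t(x)|$ for $x\in U$, and $f_t(x)=0$ otherwise. Give the edge $xy$ the weight
\[
w_{xy}=\sum_tf_t(x)f_t(y)\le s^2.
\]
Let $M$ be the adjacency matrix of $H$. Splitting $f_t$ into a constant vector and a vector orthogonal to the constants gives
\[
f_t^{\top}Mf_t\ \ge\ \frac dN\Bigl(\sum_xf_t(x)\Bigr)^2-2\sqrt d\,\sum_xf_t(x)^2.
\]
We have $\sum_{t,x}f_t(x)\ge sN/3$ and $\sum_{t,x}f_t(x)^2\le s^2N$. Sum over $t$ and apply the Cauchy--Schwarz inequality to obtain
\[
\sum_{xy\in E(H)}w_{xy}=\frac12\sum_tf_t^{\top}Mf_t\ \ge\ Ns^2\Bigl(\frac d{18R}-\sqrt d\Bigr)\ \ge\ 11Ns^3.
\]
The last step uses $d/(18R)\ge12s$ and $\sqrt d\le s$. The edges of $Z$ have total weight at most $4Ns^3$, so the other edges have total weight at least $7Ns^3$.

An edge $xy$ inside $U$ fails to collide exactly when $\pi_{xy}$ avoids $\bigcup_tD_t(x)\times D_t(y)$. This set has $w_{xy}$ pairs, since the lists of $x$ are disjoint. By Lemma~\ref{lem:avoid} and independence, the probability that no edge outside $Z$ collides is at most
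\[
2^{-7Ns^3/q}\le q^{-7sN}.
\]

It remains to count the choices. The hypothesis on $R$ gives $R<q$ and $s\le d/216$. A vertex either lies outside $U$ or has $s$ pairs of a color and a time. So there are at most $(1+(qR)^s)^N\le q^{2sN}$ schedules. The number of sets of at most $4sN$ among the $Nd/2$ edges is at most $(ed/(8s))^{4sN}\le q^{4sN}$. Hence some schedule has at most $4sN$ colliding edges with probability at most $q^{-sN}<1$.
\end{proof}

\subsection{Proof of the main theorem for conflict coloring}\label{subsec:main}

We now prove Theorem~\ref{thm:main}. We will have $\gamma\le1$, so we may assume $q\le\Delta^2$. Consider a $T$-round algorithm for $n$-vertex trees, and let $R=T+1$. Take $H$ from Lemma~\ref{lem:graphs} with $j=T+2$. Its girth is at least $2R+2$, and $N\le\Delta^{\kappa(T+2)}$.

If $H$ has a radius-$R$ rule, then $R\le d/(216s)$ is impossible for $s=\lceil\sqrt{q\log q}\,\rceil$. It would imply $s\le d/4$, and Lemmas~\ref{lem:extract} and~\ref{lem:hard} would contradict each other. So the existence of a rule implies
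\begin{equation}\label{eq:rounds}
T+1>\frac d{216s}\ge\frac{\Delta}{864\sqrt{q\log q}}.
\end{equation}

\paragraph{Deterministic algorithms.}
If $N>n$, then $T+2\ge(\log_\Delta n)/\kappa$. Otherwise, give the vertices of $H$ distinct identifiers from $[n]$, and run the algorithm on $H$ with the parameters $n$ and $\Delta$. With the identifiers fixed, the output of $x$ depends only on the bijections on $B_R(x)$.

Consider an edge $xy$. Take the tree formed by $B_R(xy)$, and attach to one of its leaves a path carrying all unused identifiers, with arbitrary bijections. The result is an $n$-vertex tree of maximum degree at most $\Delta$. The leaf is at distance at least $T+1$ from both $x$ and $y$, so these two vertices produce the same outputs as in $H$. Their outputs are therefore colors that satisfy the constraint on $xy$. We have obtained a radius-$R$ rule, and \eqref{eq:rounds} holds.

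\paragraph{Randomized algorithms.}
If $N\Delta^6\ge\log n$, then $T+2\ge(\log_\Delta\log n)/(\kappa+3)$. Otherwise $N\le n$, and we run the algorithm on $H$ as above, with an independent random string at each vertex. Fix an edge and an $R$-view of it. By the same tree construction, the outputs on this edge are invalid with probability at most $1/n$. The number of pairs of an edge and an $R$-view is at most
\[
N\Delta\,(q!)^{N\Delta}\le2^{N\Delta(q^2+1)}\le2^{N\Delta^6}<n.
\]
So one choice of the random strings succeeds for all these pairs. Fixing it gives a radius-$R$ rule, and \eqref{eq:rounds} holds again.

The theorem follows with $\gamma=\min\{1/864,\,1/(\kappa+3)\}$.\qed

\section{The Lower Bound under Limited Counting}\label{sec:counting}

We now turn to ordinary coloring in the $b$-counting model. The adversary again appoints guards only when it must. Here it no longer needs Hall's condition to find them. If a vertex already has $b$ neighbors with the same history, one more such neighbor can be added without the vertex noticing.

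Fix a $T$-round algorithm and a number $k$ as in Theorem~\ref{thm:counting}(a). Since $m>q$, we have $T\ge1$. All trees in this section are finite, properly $m$-colored, and of maximum degree at most $\Delta$.

\subsection{Views and stars}

For a multiset $\Sigma$, let $\capb(\Sigma)$ be obtained by lowering every multiplicity above $b$ to $b$. For any map $g$,
\begin{equation}\label{eq:cap}
\capb(g(\Sigma))=\capb(g(\capb(\Sigma))).
\end{equation}
In this section, the \emph{$0$-view} of a vertex is its input color. Its \emph{$(t+1)$-view} is the pair $X=(X^-,\nb(X))$, where $X^-$ is its $t$-view and $\nb(X)$ is the capped multiset of the $t$-views of its neighbors. A view determines all earlier views of the same vertex. By \eqref{eq:cap} and induction, it also determines the state of the vertex. So the output is a function $A$ of the $T$-view.

We only consider views that occur in some tree. Two $t$-views are \emph{adjacent} if they occur at the two ends of an edge of some tree. For adjacent $t$-views $X$ and $Y$, define the nonempty set
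\[
\ext(X,Y)=\{X'\mid X'\text{ is a $(t+1)$-view},\ (X')^-=X,\ Y\in\nb(X')\}.
\]
A \emph{star} for a $t$-view $X$ is a multiset $\Sigma$ of at most $\Delta$ views adjacent to $X$. If $t\ge1$, we also require $\capb(\{Y^-\mid Y\in\Sigma\})=\nb(X)$, where the braces denote a multiset.

\begin{lemma}[\textbf{Gluing}]\label{lem:glue}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item Any $X'\in\ext(X,Y)$ and $Y'\in\ext(Y,X)$ are adjacent.
\item If $\Sigma$ is a star for the $t$-view $X$, then $(X,\capb(\Sigma))$ occurs as a $(t+1)$-view.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take a tree with an edge $uv$, where $u$ has $(t+1)$-view $X'$ and $v$ has $t$-view $Y$. Take another tree with an edge $u'v'$, where $u'$ has $t$-view $X$ and $v'$ has $(t+1)$-view $Y'$. Cut both edges, and join the side of $u$ to the side of $v'$ by the edge $uv'$. Degrees are unchanged and the coloring stays proper. In the original trees, $v'$ has the same views as $v$ up to level $t$, and $u$ has the same views as $u'$. By induction on $r\le t+1$, every vertex of the new tree keeps its $r$-view.

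(b) For each element $Y$ of $\Sigma$, take a separate tree with an edge whose ends have views $X$ and $Y$, and keep the side of $Y$. Attach all these sides to a new root that has the input color of $X$. We show by induction on $r\le t$ that the root has the $r$-view determined by $X$, and that all other vertices keep their $r$-views.

This is clear for $r=0$. For $r\ge1$, the assertion for the other vertices follows from the induction hypothesis. For the root, compare it with a vertex $z$ that has view $X$ in some tree. By the definition of a star, $\Sigma$ and the neighbors of $z$ give the same capped multiset of $(t-1)$-views. By \eqref{eq:cap}, they also give the same capped multiset of $(r-1)$-views. So the root and $z$ have the same $r$-view. This completes the induction, and the $(t+1)$-view of the root is $(X,\capb(\Sigma))$.
\end{proof}

For adjacent $T$-views, let $K(X,Y)=\{A(X)\}$. For adjacent $t$-views with $t<T$, let
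\[
K(X,Y)=\bigcup_{X'\in\ext(X,Y)}\ \bigcap_{Y'\in\ext(Y,X)}K(X',Y').
\]
This is well defined by Lemma~\ref{lem:glue}(a). We say that $Y$ \emph{contests $\alpha$ at $X$} if $\alpha\notin K(X,Y)$.

\begin{claim}\label{cl:count-contest}
Let $X$ and $Y$ be adjacent $t$-views, and let $\alpha\in[q]$.
\begin{enumerate}[label=(\alph*)]
\item At least one of $X$ and $Y$ contests $\alpha$ at the other.
\item If $t<T$ and $Y$ contests $\alpha$ at $X$, then for every $X'\in\ext(X,Y)$, some $Y'\in\ext(Y,X)$ contests $\alpha$ at $X'$.
\end{enumerate}
\end{claim}

\begin{proof}
Part (b) restates the definition. For $t=T$, part (a) holds because the algorithm is correct. For $t<T$, suppose that $X'$ witnesses $\alpha\in K(X,Y)$ and $Y'$ witnesses $\alpha\in K(Y,X)$. Then $\alpha\in K(X',Y')\cap K(Y',X')$, contradicting part (a) for $t+1$.
\end{proof}

\subsection{Maintaining a clique of views}

Put $a=\Delta-b(k-1)$. For $t=0,\dots,T-1$, we construct pairwise adjacent $t$-views $X_1^t,\dots,X_k^t$ and a star $\Sigma_i^t$ for each $X_i^t$. The star consists of $b$ copies of every $X_j^t$ with $j\ne i$, together with at most $a$ further views called \emph{guards}. Each guard is assigned one color, which it contests at $X_i^t$.

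A color is \emph{exposed} at $(i,t)$ if no $X_j^t$ with $j\ne i$ contests it at $X_i^t$. By Claim~\ref{cl:count-contest}(a), each color is exposed for at most one index at each level.

All indices start \emph{active}. At each level, an active index adds a guard for every exposed color that has none yet. If this would bring its number of guards above $a$, it adds none and becomes inactive for good. An inactive index keeps its view and its star. It remains to show that the guards can be found.

\paragraph{Level $0$.}
Any two distinct input colors are adjacent. By Claim~\ref{cl:count-contest}(a), for each $\alpha\in[q]$ there is at most one input color at which no other input color contests $\alpha$. Since $m\ge q+k$, we can choose distinct $X_1^0,\dots,X_k^0$ at which every $\alpha$ is contested by some input color. These contesting input colors serve as guards.

\paragraph{From level $t$ to level $t+1\le T-1$.}
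Let $X_i^{t+1}=(X_i^t,\capb(\Sigma_i^t))$. By Lemma~\ref{lem:glue}, these are pairwise adjacent views. Also $X_i^{t+1}\in\ext(X_i^t,Y)$ for every $Y\in\Sigma_i^t$.

In $\Sigma_i^t$, replace the $b$ copies of each $X_j^t$ by copies of $X_j^{t+1}$. Replace each guard $Y$ by a view in $\ext(Y,X_i^t)$ that contests the same color at $X_i^{t+1}$. Such a view exists by Claim~\ref{cl:count-contest}(b). The result is a star for $X_i^{t+1}$.

Now let $i$ be active, and let $\alpha$ be a color without a guard that is exposed at $(i,t+1)$. Then $\alpha$ was not exposed at $(i,t)$, so some $X_j^t$ contests it at $X_i^t$. By Claim~\ref{cl:count-contest}(b), some $Y'\in\ext(X_j^t,X_i^t)$ contests $\alpha$ at $X_i^{t+1}$. We use $Y'$ as the guard of $\alpha$.

Its previous view is $(Y')^-=X_j^t$, which is already the previous view of $b$ elements of the star. So the capped multiset of previous views does not change. As long as there are at most $a$ guards, we still have a star.

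\subsection{Proof of the main theorem for limited counting}

Suppose that an index $i$ is still active after level $T-1$. Then every color is contested at $X_i^{T-1}$ by some element of $\Sigma_i^{T-1}$. By Lemma~\ref{lem:glue}(b), $X=(X_i^{T-1},\capb(\Sigma_i^{T-1}))$ is a $T$-view. By Claim~\ref{cl:count-contest}(b), some $T$-view $Y'$ contests $A(X)$ at $X$. This is impossible, since $K(X,Y')=\{A(X)\}$.

Hence all $k$ indices become inactive, and each of them has at least $a+1$ exposed colors over the $T$ levels. There are at most $q$ exposures per level. Therefore
\[
Tq\ge k(a+1)=k\,\bigl(\Delta+1-b(k-1)\bigr).
\]
If $m\ge q+\Delta$, take $k=\lfloor\Delta/(2b)\rfloor+1\le\Delta$. Then $k>\Delta/(2b)$ and $a\ge\Delta/2$, so $Tq>\Delta^2/(4b)$. This proves Theorem~\ref{thm:counting}(a). Part (b) is proved in Appendix~\ref{app:counting}.\qed

\section{Conclusion}\label{sec:conclusion}

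We have determined, up to polylogarithmic factors, the dependence on $\Delta$ of conflict coloring in the greedy regime. We have also determined, up to a constant factor, that of $(\Delta+1)$-coloring in SET-LOCAL. Both proofs show that an algorithm must obtain many colors that few neighbors contest, and then bound how fast it can do so.

The proof of Theorem~\ref{thm:main} does not carry over to ordinary coloring. If all bijections are the identity, the vertices can take their lists from a common partition of the palette, and Lemma~\ref{lem:hard} has no analogue. On a tree, however, every correspondence instance is ordinary coloring in which each vertex has its own names for the colors. So an algorithm that lowers the exponent $1/2$ for ordinary $(\Delta+1)$-coloring must exploit the fact that colors have common names. For conflict coloring itself, the exact power of $\log\Delta$ remains open.

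\appendix

\section{Details and Proofs of the Matching Algorithms}

Both algorithms start with Linial's algorithm~\cite{Linial92}. It turns a proper $m$-coloring into a proper coloring with $m_0=O(\Delta^2)$ colors in $O(\log^*m)$ rounds, using only the set of colors in each neighborhood. We call the result the \emph{base coloring}. We may assume that $\Delta$ is large, since otherwise we can color greedily, one base color at a time.

\subsection{The core stage}

The following is the core stage of \cite{FYZ22}, which originates in \cite{BEG21}. We use a variable threshold and the polynomial formulation of \cite{Maus21}.

\begin{lemma}\label{lem:core}
Let $b,h\ge1$ be integers, and let $\lambda>2h\Delta/b$ be a prime with $\lambda^h\ge m_0$. In $\lambda$ rounds of the $b$-counting model, every vertex can settle in one of $\lambda$ classes so that it has fewer than $b$ \emph{parents}. Here a parent of $v$ is a neighbor in the same class that settled no later than $v$.
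\end{lemma}

\begin{proof}
Assign to the base colors distinct nonconstant polynomials of degree at most $h$ over $GF(\lambda)$. There are $\lambda^{h+1}-\lambda\ge m_0$ such polynomials. Let $P_v$ be the polynomial of $v$.

In round $t\in[\lambda]$, an unsettled vertex $v$ proposes $P_v(t)$, and a settled vertex repeats its class. Vertex $v$ settles in class $P_v(t)$ if fewer than $b$ neighbors send this value. This test can be made with counts capped at $b$. All parents of $v$ send that value in that round, so there are fewer than $b$ of them.

An unsettled neighbor agrees with $v$ in at most $h$ rounds, because their polynomials differ. A settled neighbor agrees with $v$ in at most $h$ rounds, because $P_v$ is nonconstant. If $v$ never settled, we would have $\lambda b\le2h\Delta$, a contradiction.
\end{proof}

On each edge inside a class, at least one endpoint is a parent of the other. Vertices include their base color, class, and settling time in all later messages, so each vertex recognizes the messages of its parents.

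\subsection{Correspondence coloring}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We adapt the set families of Maus and Tonoyan~\cite{MT20} to arbitrary bijections. Put $\tau=\lceil10\log q\rceil$ and $b=\lfloor\sqrt{q/(12\tau)}\rfloor$. A \emph{type} is a pair consisting of a base color and a set $L\subseteq[q]$ with $|L|\ge q/2$. Give each type a family of $q^3$ independent, uniformly random subsets of $L$ of size $b\tau$. The probability that such a subset meets a fixed set of size $b\tau$ in at least $\tau$ colors is at most
\[
\binom{b\tau}{\tau}\Bigl(\frac{2b\tau}q\Bigr)^\tau\le\Bigl(\frac{2eb^2\tau}q\Bigr)^\tau\le2^{-\tau}\le q^{-10}.
\]

Fix distinct types $\theta,\theta'$ and a permutation $\sigma$ of $[q]$. Call a member $S$ of the family of $\theta$ \emph{bad} if $|S\cap\sigma(S')|\ge\tau$ for some $S'$ in the family of $\theta'$. Given the latter family, the members are bad independently, each with probability at most $q^{-7}$. So at least $q^2$ members are bad with probability at most $(q^3\cdot q^{-7})^{q^2}=q^{-4q^2}$. There are at most $(m_02^q)^2q!<q^{4q^2}$ triples $(\theta,\theta',\sigma)$. Hence we can fix the families so that every triple has fewer than $q^2$ bad members. All vertices use these families.

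Apply Lemma~\ref{lem:core} with $h=\lceil\log m_0\rceil$ and a prime $\lambda=O(h\Delta/b)$. Then process the classes in order, spending three rounds on each. A vertex $v$ of the current class acts as follows.
\begin{enumerate}
\item It announces its type, where $L$ is the set of colors compatible with its already colored neighbors. Note that $|L|\ge q-\Delta\ge q/2$.
\item It announces a member $S_v$ of its family that is not bad for the type of any parent $u$ and the permutation $\pi_{uv}$. Neighbors have distinct types and $bq^2\le q^3$, so such a member exists.
\item It takes and announces a color of $S_v$ that lies in $\pi_{uv}(S_u)$ for no parent $u$. The parents exclude fewer than $b\tau=|S_v|$ colors.
\end{enumerate}
The first step handles edges to earlier classes, and the third handles edges inside the class. So the coloring is valid. After Linial's algorithm, we have used $O(\lambda)=O(\Delta\log^{3/2}\Delta/\sqrt q)$ rounds.
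\end{proof}

\subsection{Ordinary coloring with limited counting}\label{app:counting}

\begin{proof}[Proof of Theorem~\ref{thm:counting}(b)]
Let $b\le\sqrt\Delta$. Apply Lemma~\ref{lem:core} with $h=4$ and a prime $\lambda=\Theta(\Delta/b)$. Such a prime can satisfy $\lambda^4\ge m_0$ because $\Delta/b\ge\sqrt\Delta$. We continue with the shifted polynomials of \cite{Barenboim16}, as in the transition-out stage of \cite{FYZ22}.

Take a prime $\mu=\Theta(\sqrt\Delta)$ with $\mu\ge5\sqrt\Delta$ and $\mu^4\ge m_0$. Assign to the base colors distinct polynomials over $GF(\mu)$ of degree at most $4$ with zero constant term. If $Q_v$ is the polynomial of $v$, its lists are
\[
C_{v,i}=\{z\mu+((Q_v(z)+i)\bmod\mu)\mid z\in[\mu]\},\qquad i\in[\mu].
\]
These lists partition $[\mu^2]$. Any two lists of adjacent vertices share at most $4$ colors.

Process the classes in order, spending two rounds on each. A vertex of the current class first announces one of its lists that contains at most $\Delta/\mu$ colors already taken by its neighbors. It then takes and announces the smallest color of this list that is neither taken by a neighbor nor in the announced list of a parent. Both steps need only the set of received messages, and the resulting coloring is proper.

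At most $\Delta/\mu+4(b-1)<\mu$ colors of the list are excluded. So the chosen color exists and has $z\le\Delta/\mu+4(b-1)$. It is therefore smaller than $\Delta+4b\mu$. We have obtained a coloring with $\Delta+O(b\sqrt\Delta)=O(\Delta)$ colors in $O(\Delta/b+\log^*m)$ rounds.

Finally, we remove the colors above $\Delta$ one per round. The vertices of the color being removed move to a color in $[\Delta+1]$ that no neighbor holds. This takes $O(b\sqrt\Delta)$ rounds, which is $O(\Delta/b)$ when $b\le\Delta^{1/4}$.
\end{proof}

\end{document}
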